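\documentclass[12pt,a4paper]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage[breaklinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\on}{\mathrm{on}}
\newcommand{\off}{\mathrm{off}}
\newcommand{\bsum}{\mathbin{\natural}}

\begin{document}

\title[Rabinowitz Floer homology and the choice of filling]{Rabinowitz Floer homology\\ and the choice of filling}
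\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given finitely many Weinstein domains of the same dimension $2n\ge 4$, we construct a single contact manifold with Weinstein fillings whose wrapped Fukaya categories and symplectic homology rings are those of the given domains. For $n\ge3$, vanishing first Chern classes and characteristic zero, the same holds for the Rabinowitz Floer homology rings. In particular, in every dimension there is a contact manifold with two Stein fillings such that symplectic homology and Rabinowitz Floer homology are zero for one and infinite dimensional for the other. For $n\ge 3$, almost symplectomorphic domains can be treated without changing their diffeomorphism type. We prove a similar statement for Lagrangian fillings of a Legendrian sphere.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

In this paper we study how Floer theory can vary when a contact manifold is kept fixed and its filling changes. We show that for finite families of Weinstein fillings there is no constraint at all on the wrapped Fukaya categories or on symplectic homology.

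Our starting point is the work of Cieliebak and Oancea~\cite{CO-Frob} on Frobenius algebras and open-closed TQFTs in Tate vector spaces. Their main infinite dimensional example is the Rabinowitz Floer homology of the boundary of a Liouville domain $W$, see~\cite{CF,CHO}. The open sector is given by the Legendrian boundary of an exact Lagrangian in $W$. The generators of Rabinowitz Floer homology all lie on $\p W$, and in~\cite{CO-Frob} it is denoted $SH_*(\p W)$. However, the curves that define the differential and the product may enter $W$, so we will write $RFH_*(\p W,W)$. It is a basic question to what extent this algebra is an invariant of the contact manifold $\p W$. The simplest case concerns its vanishing, which by a theorem of Ritter~\cite{Ritter} is equivalent to the vanishing of the symplectic homology $SH_*(W)$.

Several results give independence of the filling under additional hypotheses. Seidel and Smith proved that all Liouville fillings of the standard sphere have vanishing symplectic homology~\cite{Seidel}. Cieliebak, Frauenfelder and Oancea proved independence of Rabinowitz Floer homology under a condition on Conley--Zehnder indices~\cite{CFO}. For asymptotically dynamically convex contact manifolds and topologically simple fillings, Lazarev proved that positive symplectic homology is independent of the filling~\cite{Laz-flex}, and Zhou proved the same for the vanishing of symplectic homology~\cite{Zhou}. Our main result shows that nothing of this kind survives in general. We write $\cW(W)$ for the wrapped Fukaya category and use coefficients in an arbitrary field $\bk$.

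\begin{theorem}\label{thm:main}
Let $W_1,\dots,W_r$ be Weinstein domains of the same dimension $2n\ge4$. There exist Weinstein domains $W_1',\dots,W_r'$ with \emph{contactomorphic boundaries}, independent of $\bk$, with the following properties.

(a) Up to Weinstein homotopy $W_i$ is a subdomain of $W_i'$, and the Viterbo restriction functor is an equivalence
$$
\cW(W_i')\simeq\cW(W_i).
$$
In particular, $SH_*(W_i')$ and $SH_*(W_i)$ are isomorphic rings.

(b) If $n\ge3$ and the $W_i$ are almost symplectomorphic to each other, then the $W_i'$ can be chosen such that the cobordisms $W_i'\setminus W_i$ are smoothly trivial.

(c) If $n\ge 3$, all $c_1(W_i)$ vanish and $\bk$ has characteristic zero, then there are ring isomorphisms
$$
RFH_*(\p W_i',W_i')\simeq RFH_*(\p W_i,W_i).
$$
\end{theorem}

Here ``almost symplectomorphic'' means diffeomorphic by a map which preserves the homotopy class of the symplectic form as a nondegenerate $2$-form. The case $r=2$ already settles the question about vanishing.

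\begin{corollary}\label{cor:vanishing}
For every $n\ge2$ there is a closed contact manifold of dimension $2n-1$ with two Weinstein fillings such that, over every field, symplectic homology and Rabinowitz Floer homology are zero for the first filling and infinite dimensional for the second. If $n\ge3$, both fillings can be chosen diffeomorphic to $D^*S^n$.
\end{corollary}

We know of no earlier example, in any dimension $2n\ge4$, of a contact manifold with one Liouville filling whose symplectic homology vanishes and another one whose symplectic homology does not. The open sector behaves in the same way, even when the ambient filling is fixed.

\begin{theorem}\label{thm:open}
For every $n\ge2$ there is a Weinstein domain of dimension $2n$ whose boundary contains a Legendrian sphere with two Lagrangian disc fillings, such that wrapped Floer homology and Lagrangian Rabinowitz Floer homology are zero for the first disc and infinite dimensional for the second.
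\end{theorem}

The proofs rest on one local construction, which we call the \emph{switch}. It consists of a contact manifold $\Sigma$, a Legendrian sphere $\Gamma\subset\Sigma$, and two Weinstein fillings $V_\on$ and $V_\off$ of $\Sigma$, which are diffeomorphic to balls if $n\ge3$. Given a critical handle with attaching sphere $\Lambda$, we take a contact connected sum with $\Sigma$ and attach the handle along $\Lambda\#\Gamma$ instead. If $\Sigma$ is filled by $V_\on$, the wrapped Fukaya category is the same as before. If $\Sigma$ is filled by $V_\off$, it is the same as if the handle had not been attached. The contact boundary is the same in both cases. By installing a switch on every critical handle we realize all subhandlebodies of a Weinstein domain, as far as Floer theory can tell, as fillings of one contact manifold (Theorem~\ref{thm:switching}).

Contact manifolds with many Weinstein fillings have been known for a long time, see for example Ozbagci--Stipsicz~\cite{OS} and Oba~\cite{Oba}, where the fillings are distinguished by their topology. The earlier result closest to ours is due to Lazarev~\cite{Laz-max}. He constructs, in high dimensions, Weinstein cobordisms from finitely many almost contactomorphic contact manifolds to a common one. This yields fillings of one contact manifold which contain prescribed subdomains. Nonvanishing of symplectic homology passes from a subdomain to the ambient domain, but vanishing does not. The point of Theorem~\ref{thm:main} is that the cobordisms can be made invisible to Floer theory for all $i$ at once.

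The switch combines two known ideas. The first comes from low dimensional topology: a link with three components, one of which cancels against either of the other two, gives two different handlebodies with the same boundary. See Manolescu--Piccirillo~\cite{MP}, and Casals--Etnyre--Kegel~\cite{CEK} for a contact version in dimension three. The second is to control a Weinstein subdomain through the objects represented by the discs that were removed, as in Lazarev--Sylvan~\cite{LS}. For other handles which are algebraically trivial but not flexible see Murphy--Siegel~\cite{MS} and Ekholm~\cite{Ek-nonloose}. Our Floer theoretic input consists of the structural theorems of Ganatra--Pardon--Shende~\cite{GPS2,GPS3}. The Legendrian surgery formula~\cite{BEE} is used only for part~(c) of Theorem~\ref{thm:main}.

The paper is organized as follows. In~\S\ref{sec:prelim} we state the results from the literature that we need. In~\S\ref{sec:switch} we construct the switch, and in~\S\ref{sec:switching} we compute its effect on wrapped Fukaya categories. Theorem~\ref{thm:main} is proved in~\S\ref{sec:fillings}. In~\S\ref{sec:spheres} we specialize to cotangent bundles of spheres and prove Corollary~\ref{cor:vanishing} and Theorem~\ref{thm:open}.

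\section{Handles and wrapped Fukaya categories}\label{sec:prelim}

\subsection*{Conventions}
Weinstein domains are compact and connected, of dimension $2n\ge4$, and we consider them up to Weinstein homotopy. Our reference is~\cite{CE}. Legendrian spheres are parametrized, and isotopies respect the parametrizations. The space $J^1S^{n-1}$ has coordinates $(x,y,z)$ and contact form $dz-y\,dx$. For a function $h$ on $S^{n-1}$ we denote by $j^1h$ the Legendrian sphere $x\mapsto(x,dh(x),h(x))$.

Floer theory is $\Z/2$-graded, with trivial background class. If the first Chern class is trivialized one can use $\Z$-gradings throughout. Indeed, the Legendrians $B,G,\Gamma$ of~\S\ref{sec:switch} have Maslov class zero, so the trivialization extends over all handles that we attach.

\subsection*{Handles and surgery}
Let $L$ be a link of Legendrian spheres in the boundary of a Weinstein domain $X$. We write $X\cup H_L$ for the result of attaching critical handles along $L$. The boundary of a cocore disc is called a \emph{belt sphere}. The Liouville flow identifies $\p X\setminus L$ with the complement of the belt spheres in $\p(X\cup H_L)$, and we use this identification without further mention. In particular, a handle attached to $X\cup H_L$ away from the belt spheres may equally well be attached to $X$ first.

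The boundary $\p(X\cup H_L)$ is the contact $(-1)$-surgery of $\p X$ along $L$. The inverse operation is contact $(+1)$-surgery, see~\cite{Avdek,ConE}. Both surgeries are defined for any parametrized Legendrian sphere. They take place in an arbitrarily small neighborhood of the sphere, and they are natural under contactomorphisms. Contact $(+1)$-surgery on $\p(X\cup H_L)$ along the belt spheres gives back $\p X$, by a contactomorphism which agrees with the above identification away from the belt spheres.

The following lemma is standard.

\begin{lemma}\label{lem:belt}
Identify a neighborhood of a Legendrian sphere $L\subset\p X$ with a neighborhood of $j^10$ in $J^1S^{n-1}$. The pushoffs $j^1(-s)$, for small $s>0$, can be reparametrized in $s$ so as to extend to a Legendrian isotopy in $\p(X\cup H_L)$ which starts at the belt sphere.
\end{lemma}

\begin{proof}
The model handle lies in $\R^n\times\R^n$, with Liouville form $2p\,dq+q\,dp$ and Liouville field $2p\,\p_p-q\,\p_q$. The hypersurface $\{|q|=1\}$ is identified with $J^1S^{n-1}$ by $x=q$, $z=\langle p,q\rangle$, with $-y$ the component of $p$ tangent to the sphere. The attaching sphere is $\{p=0\}$. The belt sphere is $\{q=0\}$ in the hypersurface $\{|p|=1\}$, and we parametrize it by $\theta\mapsto(-\theta,0)$. The spheres $\theta\mapsto(-\theta,\sigma\theta)$, $\sigma\ge0$, are Legendrian in $\{|p|=1\}$. For $\sigma>0$ the Liouville flow takes them to $\theta\mapsto(-\sigma^2\theta,\theta)$, which is $j^1(-\sigma^2)$.
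\end{proof}

\subsection*{Wrapped Fukaya categories}
Let $\ff\subset\p X$ be a closed Legendrian submanifold. We denote by $\cW(X,\ff)$ the idempotent complete triangulated envelope of the partially wrapped Fukaya category with stop $\ff$, as defined in~\cite{GPS1,GPS2}. Thus $\cW(X)=\cW(X,\varnothing)$. Each component $L$ of $\ff$ has a \emph{linking disc} $D_L\in\cW(X,\ff)$, which is well defined up to shift. The linking disc of a Legendrian disjoint from the stop is a zero object. Inclusions of stopped Liouville sectors induce functors.

\begin{theorem}[Ganatra--Pardon--Shende~\cite{GPS2}]\label{thm:GPS}
Let $X$ be a Weinstein domain.

(i) \emph{(Wrapping triangle, Theorem~1.10 there.)} Let $K_0$ and $K_1$ be related by an isotopy of exact cylindrical Lagrangians whose boundary crosses $\ff$ exactly once, transversely, at a point of the component $L$. Then $K_0$, $K_1$ and $D_L$ form an exact triangle in $\cW(X,\ff)$, up to order and shifts. Isotopies which avoid $\ff$ induce isomorphisms.

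(ii) \emph{(Handle attachment.)} Let $L$ be a link of Legendrian spheres disjoint from $\ff$. There is a functor
$$
\iota:\cW(X,L\cup\ff)\to\cW(X\cup H_L,\ff),
$$
induced by the inclusion of the complement of a neighborhood of $L$. It sends the linking discs of $L$ to the cocores, and those of $\ff$ to linking discs.

(iii) \emph{(Viterbo restriction.)} There is a functor $\cW(X\cup H_L)\to\cW(X)$ which is the quotient by the cocores of $H_L$. Its composition with $\iota$ is the stop removal functor $\cW(X,L)\to\cW(X)$. Attaching subcritical handles does not change $\cW(X)$.
\qed
\end{theorem}

It follows from (iii) that Viterbo restriction sends the cocore of a handle of $X$, whose belt sphere avoids $L$, to the same cocore. We will also use the following two theorems.

\begin{theorem}[Ganatra--Pardon--Shende~{\cite[Theorem~1.1]{GPS3}}]\label{thm:sheaves}
Let $M$ be a real analytic manifold and $\ff\subset S^*M$ a closed subanalytic isotropic subset. The opposite of $\cW(T^*M,\ff)$ is equivalent to the category of compact objects among sheaves on $M$ with microsupport at infinity in $\ff$. Cotangent fibres correspond to corepresentatives of stalks, and linking discs to corepresentatives of microstalks. \qed
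\end{theorem}

\begin{theorem}[\cite{Ganatra,Gao,CDGG,GPS2}]\label{thm:HH}
For a Weinstein domain $X$ the closed-open map is a ring isomorphism from $SH_*(X)$ to the Hochschild cohomology of $\cW(X)$, up to the usual reindexing. \qed
\end{theorem}

\section{The switch}\label{sec:switch}

\subsection*{Four Legendrian spheres}
Let $N=S^{n-1}\times[-1,3]$, with coordinates $(x,z)$. Let $E$ be the Weinstein domain whose completion is the convex completion of the Liouville sector $T^*N$. Up to homotopy this completion is $T^*S^{n-1}\times\mathbb C$. So $E$ is subcritical, with one handle of index $0$ and one of index $n-1$. The boundary $\p E$ contains the cosphere bundle of the interior of $N$. The codirections with positive $dz$-component form an open subset
$$
\{(x,y,z)\in J^1S^{n-1}\,:\,-1<z<3\}\subset\p E,
$$
in which $j^1h$ is the upward conormal of the graph of $h$.

Fix a Morse function $h:S^{n-1}\to(0,2)$ with distinct critical values such that
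\begin{itemize}
\item $1$ is a regular value of $h$, and $h$ takes values on both sides of $1$;
\item if $n\ge3$, then $\{h\ge1\}$ is diffeomorphic to $S^1\times D^{n-2}$.
\end{itemize}
Consider the three Legendrian spheres
$$
A=j^10,\qquad B=j^1h,\qquad G=j^11 .
$$
They are disjoint because $h>0$ and $1$ is a regular value. The fronts of $B$ and $G$ cross transversely over $h^{-1}(1)\ne\varnothing$. Fix points $x_0,x_1\in S^{n-1}$ with $h(x_0)<1$ and $h(x_1)=1$.

The fourth sphere $\Gamma$ is a small unknot which links $G$ over $x_0$. Choose coordinates $x\in\R^{n-1}$ centered at $x_0$ and set
$$
F(x,w)=\tfrac13w^3-(1-|x|^2)w+2|x|^2,\qquad F_\delta(x,w)=1+\delta^2F(x/\delta,w)
$$
for $w\in\R$ and small $\delta>0$. We define
$$
\Gamma=\{(x,\p_xF_\delta,F_\delta)\,:\,\p_wF_\delta=0\}.
$$
The equation $\p_wF=0$ defines the sphere $|x|^2+w^2=1$. Without the term $2|x|^2$, the function $F$ generates the standard Legendrian unknot, and adding that term is a contact isotopy. So $\Gamma$ is a standard unknot in a Darboux ball. We have $\p_xF=2(w+2)x$. Hence $\Gamma$ meets $\{y=0\}$ transversely, in exactly the two points
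\begin{equation}\label{eq:two-points}
(x,y,z)=(x_0,\,0,\,1\pm\tfrac23\delta^2).
\end{equation}
We take $\delta$ so small that the front of $\Gamma$ lies strictly above the graph of $h$ and away from $\{x=x_1\}$, and that $h$ has no critical value in $[1-\delta^2,1+\delta^2]$. Then $\Gamma$ is disjoint from $A$, $B$ and $G$.

Choose $\eps>0$ smaller than $\frac23\delta^2$ and $\min h$. For $t\in[0,1]$ set
$$
A^B_t=j^1\bigl(t(h-\eps)\bigr),\qquad A^G_t=j^1\bigl(t(1-\eps)\bigr).
$$
These Legendrian isotopies connect $A$ to pushoffs of $B$ and $G$.

\begin{lemma}\label{lem:crossings}
(i) The isotopy $A^B_t$ avoids $B$ and $\Gamma$. It crosses $G$ once for each critical point of $h$ with value $>1$.

(ii) The isotopy $A^G_t$ avoids $G$. It crosses $B$ once for each critical point of $h$ with value $<1$, and it crosses $\Gamma$ exactly once.

All crossings are transverse and occur at distinct times. In (i) the sign of a crossing is $(-1)^{\mathrm{index}}$, up to an overall sign.
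\end{lemma}

\begin{proof}
The front of $A^B_t$ lies strictly below those of $B$ and $\Gamma$. Crossings with $G$ are the zeros of
$$
(x,t)\mapsto\bigl(t\,dh(x),\,t(h(x)-\eps)-1\bigr).
$$
They correspond to the critical points with $h>1$. At such a zero the Jacobian is a positive multiple of the determinant of the Hessian of $h$. This proves (i). The trace of $A^G_t$ is $\{y=0,\ 0\le z\le1-\eps\}$. It meets $B$ at the critical points of $h$ with value $<1$, and it contains exactly one of the points~\eqref{eq:two-points}. This proves (ii).
\end{proof}

Finally, fix a point of $\Gamma$ with $y\neq0$ and a small Darboux ball $O\subset\p E$ around it. We take $O$ disjoint from $B$, $G$, the traces of both isotopies, and the codirections over a neighborhood of $\{x=x_1\}$. Connected sums will be performed inside $O$.

\subsection*{Two fillings}
Let $P$ be one of the spheres $B,G$, and let $Q$ be the other one. By Lemma~\ref{lem:belt}, the belt sphere in $\p(E\cup H_P)$ is Legendrian isotopic to the pushoff $A^P_1$. For small $\eps$ this isotopy avoids $Q$, $\Gamma$ and $O$. We continue it by running through $A^P_t$ backwards, and arrive at $A$. Note that in both cases we arrive at the same parametrization $x\mapsto(x,0,0)$ of $A$.

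Extend the whole isotopy to a contact isotopy $\varphi^P_t$ of $\p(E\cup H_P)$ with $\varphi^P_0=\mathrm{id}$, supported in a small neighborhood of its trace. Then $\varphi^P_t$ is the identity on $O$, and $\varphi^B_t$ is also the identity on $\Gamma$. Set
$$
Q^*=(\varphi^P_1)^{-1}(Q),\qquad \Gamma^P=(\varphi^P_1)^{-1}(\Gamma).
$$
Since $Q$ and $\Gamma$ avoid $A$, the spheres $Q^*$ and $\Gamma^P$ avoid the belt sphere. We can therefore view them as disjoint Legendrian spheres in $\p E\setminus P$.

\begin{definition}\label{def:switch}
The \emph{switch} consists of the Weinstein domains
$$
V_\on=E\cup H_{G^*},\qquad V_\off=E\cup H_{B^*},
$$
together with the Legendrian spheres $\Gamma_\on=\Gamma^B=\Gamma\subset\p V_\on$ and $\Gamma_\off=\Gamma^G\subset\p V_\off$.
\end{definition}

Thus ``on'' corresponds to $P=B$, and ``off'' to $P=G$.

\begin{proposition}\label{prop:boundary}
There is a contactomorphism $\p V_\on\to\p V_\off$ which is the identity on $O$ and maps $\Gamma_\on$ to $\Gamma_\off$.
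\end{proposition}

\begin{proof}
Let $\Sigma$ be obtained from $\p E$ by $(-1)$-surgery along $B$ and $G$ and $(+1)$-surgery along $A$. It contains $\Gamma$ and $O$. For either choice of $P$, the manifold $\Sigma$ is obtained from $\p(E\cup H_P)$ by $(+1)$-surgery along $A$ and $(-1)$-surgery along $Q$. The contactomorphism $(\varphi_1^P)^{-1}$ takes $A$ to the belt sphere and $Q$ to $Q^*$. The $(+1)$-surgery along the belt sphere gives back $\p E$. So we obtain a contactomorphism $\Sigma\to\p(E\cup H_{Q^*})$ which is the identity on $O$ and maps $\Gamma$ to $\Gamma^P$. Composing the inverse of the map for $P=B$ with the map for $P=G$ proves the claim.
\end{proof}

\begin{proposition}\label{prop:balls}
If $n\ge3$, then $V_\on$ and $V_\off$ are diffeomorphic to the ball.
\end{proposition}

\begin{proof}
We have $H_{n-1}(E;\Z)=\Z$, with $[B]=[G]=1$. Each of the two domains is homotopy equivalent to $S^{n-1}$ with one $n$-cell attached, by a map of degree $[G^*]$ and $[B^*]$ respectively.

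The isotopy $(\varphi_t^B)^{-1}(G)$ from $G$ to $G^*$ crosses the belt sphere exactly when $A^B_t$ crosses $G$. Each crossing changes the homology class in $\p E\setminus B$ by plus or minus a meridian of the belt sphere. Such a meridian is a parallel copy of $B$. By Lemma~\ref{lem:crossings}(i),
$$
[G^*]=[G]\pm\sum_{dh(x)=0,\ h(x)>1}(-1)^{\mathrm{ind}(x)}\,[B]
=1\pm\chi(\{h\ge1\})=1 .
$$
So $V_\on$ is contractible, and its boundary is a simply connected homology sphere.

The domain $V_\off$ is obtained from its boundary by attaching cells of dimension at least $n$. Hence $H_{n-1}(V_\off;\Z)$ is a quotient of $H_{n-1}(\p V_\off;\Z)$, which vanishes by Proposition~\ref{prop:boundary}. Thus $[B^*]=\pm1$, and $V_\off$ is contractible as well. The h-cobordism theorem concludes the proof.
\end{proof}

\section{Switching handles on and off}\label{sec:switching}

Let $X_0$ be a Weinstein domain and $\Lambda_1,\dots,\Lambda_m\subset\p X_0$ disjoint Legendrian spheres. For $I\subset\{1,\dots,m\}$ we denote by $X_I$ the domain obtained from $X_0$ by attaching handles along the $\Lambda_j$ with $j\in I$.

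Take $m$ copies $E_1,\dots,E_m$ of $E$, and use the index $j$ for the objects of~\S\ref{sec:switch} in the $j$-th copy. Join $E_j$ to $X_0$ by a $1$-handle, with one foot at a point of $\Lambda_j$ and the other one at the center of $O_j$. We obtain a Weinstein domain
$$
U=X_0\bsum E_1\bsum\cdots\bsum E_m ,
$$
whose boundary contains the Legendrian connected sums $\Lambda_j\#\Gamma_j$.

Given $I$, let $(V_j,\Gamma_j^*)$ be a copy of $(V_\on,\Gamma_\on)$ if $j\in I$, and a copy of $(V_\off,\Gamma_\off)$ if $j\notin I$. We perform the same connected sums with $V_j$ in place of $E_j$ and define
\begin{equation}\label{eq:XI}
X_I'=(X_0\bsum V_1\bsum\cdots\bsum V_m)\cup H_{\Lambda_1\#\Gamma_1^*}\cup\dots\cup H_{\Lambda_m\#\Gamma_m^*}.
\end{equation}

\begin{theorem}\label{thm:switching}
(a) The $2^m$ domains $X_I'$ have contactomorphic boundaries.

(b) The domain $X_I'$ is obtained from $X_I$ by attaching subcritical handles, followed by critical handles whose cocores are zero objects of $\cW(X_I')$. In particular, Viterbo restriction $\cW(X_I')\to\cW(X_I)$ is an equivalence.
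\end{theorem}

The proof uses the following computation, which is where the crossing of the fronts of $B$ and $G$ enters. Consider in $\p U$ the stop
$$
\fg=\bigcup_{j=1}^m\bigl(B_j\cup G_j\cup(\Lambda_j\#\Gamma_j)\bigr).
$$

\begin{lemma}\label{lem:vanishing}
The linking discs of $B_j$ and $G_j$ are zero objects of $\cW(U,\fg)$.
\end{lemma}

\begin{proof}
We work in one copy of $E$ and drop the index $j$. For $z\in(-1,3)$, $z\ne1$, let $T_z$ be the cotangent fibre of $N$ at $(x_1,z)$. The segment $\{x_1\}\times(-1,3)$ meets the fronts of $B$ and $G$ only at $z=1$, and it does not meet the projections of $\Gamma$ and $O$. So the $T_z$ are objects of $\cW(U,\fg)$, and they are all isomorphic for $z>1$, and likewise for $z<1$.

For $z$ near an end of the interval, $T_z$ is the product of a fibre of $T^*S^{n-1}$ with a fibre in the collar of the sector $T^*N$. This is the linking disc of a core sphere of the boundary of the sector, see~\cite{GPS2}. That sphere is disjoint from $\fg$. Hence
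\begin{equation}\label{eq:fibres-zero}
T_z=0\quad\text{in }\cW(U,\fg)\qquad\text{for all }z\neq1 .
\end{equation}

Near $(x_1,1)$ the functions $u=z-1$ and $v=z-h(x)$ are part of a coordinate system on $N$. Let $M$ be a small open box in these coordinates. The part of $\fg$ which lies over $M$ is
$$
\fg_M=\{u=0,\ \R_{>0}\,du\}\cup\{v=0,\ \R_{>0}\,dv\}.
$$
The first piece belongs to $G$ and the second one to $B$. The inclusion of $T^*M$ induces a functor $\cW(T^*M,\fg_M)\to\cW(U,\fg)$, which preserves fibres and linking discs.

Let $\cF$ be a sheaf on $M$ with microsupport at infinity in $\fg_M$. It is constant on each of the four quadrants given by the signs of $(u,v)$, and its stalks form a commutative square
$$
\begin{array}{ccc}
\cF_{++}&\longrightarrow&\cF_{+-}\\
\big\downarrow&&\big\downarrow\\
\cF_{-+}&\longrightarrow&\cF_{--}.
\end{array}
$$
The fibres of the right and bottom maps are the microstalks $\mu_G(\cF)$ and $\mu_B(\cF)$. The total fibre of the square is the microstalk of $\cF$ at the covector $du+dv$ over the center of $M$. This covector is not in the microsupport, so the square is homotopy cartesian. (This is the crossing condition of~\cite{STZ}.) We obtain an exact triangle
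$$
\mu_B(\cF)\oplus\mu_G(\cF)\to\cF_{++}\to\cF_{--}\to ,
$$
which is natural in $\cF$. By Theorem~\ref{thm:sheaves} and the Yoneda lemma, the direct sum of suitable shifts of $D_B$ and $D_G$ is the cone of a morphism between $T_{z_-}$ and $T_{z_+}$ in $\cW(T^*M,\fg_M)$, for some $z_-<1<z_+$. By~\eqref{eq:fibres-zero} this direct sum becomes zero in $\cW(U,\fg)$, and so do its summands.
\end{proof}

Now fix $I$. Set $(P_j,Q_j)=(B_j,G_j)$ for $j\in I$, and $(P_j,Q_j)=(G_j,B_j)$ for $j\notin I$. Let
$$
Z=U\cup H_{P_1}\cup\dots\cup H_{P_m},
$$
and let $C_j$ be the cocore of $H_{P_j}$. Consider in $\p Z$ the two stops
$$
\ff=\bigcup_j\bigl(Q_j\cup(\Lambda_j\#\Gamma_j)\bigr),\qquad
\ff^*=\bigcup_j\bigl(Q_j^*\cup(\Lambda_j\#\Gamma_j^*)\bigr).
$$
The isotopies $\varphi^{P_j}_t$ are the identity on $O_j$. So they combine to a contact isotopy $\varphi_t$ of $\p Z$, with $\varphi_1(\ff^*)=\ff$. Extend it to a Hamiltonian isotopy $\Phi_t$ of the completion of $Z$ which is cylindrical at infinity. Then
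$$
K_j=\Phi_1(C_j)
$$
is a Lagrangian disc with boundary $A_j$.

\begin{lemma}\label{lem:discs}
In $\cW(Z,\ff)$ we have $C_j=0$ and $D_{Q_j}=0$ for all $j$. Moreover $K_j=0$ if $j\in I$, and $K_j$ is isomorphic to a shift of $D_{\Lambda_j\#\Gamma_j}$ if $j\notin I$.
\end{lemma}

\begin{proof}
The functor $\iota:\cW(U,\fg)\to\cW(Z,\ff)$ of Theorem~\ref{thm:GPS}(ii) sends $D_{P_j}$ to $C_j$ and $D_{Q_j}$ to $D_{Q_j}$. So the first claim follows from Lemma~\ref{lem:vanishing}.

The isotopy $\Phi_t(C_j)$ starts at the zero object $C_j$. Its crossings with $\ff$ are listed in Lemma~\ref{lem:crossings}. By the wrapping triangle, a crossing with $Q_j$ does not change the isomorphism class, because $D_{Q_j}=0$. If $j\in I$ there are no other crossings. If $j\notin I$ there is exactly one other crossing, with $\Lambda_j\#\Gamma_j$. Before this crossing the object is zero, so after it the object is a shift of the linking disc.
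\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:switching}]
(a) The contactomorphism of Proposition~\ref{prop:boundary} is the identity on $O$. It therefore extends by the identity over the connected sum, and it takes $\Lambda_j\#\Gamma_\on$ to $\Lambda_j\#\Gamma_\off$. So the contact manifold $\p(X_0\bsum V_1\bsum\cdots\bsum V_m)$ and the attaching link in~\eqref{eq:XI} are independent of $I$, up to contactomorphism. Hence so is the result of the surgery.

(b) The link $\ff^*$ avoids the belt spheres of $Z$, so we can also view it as a link in $\p U$. By definition we have
$$
X_I'=U\cup H_{\ff^*}.
$$
We first attach the handles along $\Lambda_j\#\Gamma_j^*$ with $j\in I$. For these $j$ the sphere $\Gamma_j^*=\Gamma_j$ is a standard unknot in $\p E_j$, so the connected sum with it does not change the isotopy class of $\Lambda_j$. The result is $X_I\bsum E_1\bsum\cdots\bsum E_m$, which is obtained from $X_I$ by attaching subcritical handles. It remains to show that the cocores of the handles along
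\begin{equation}\label{eq:remaining}
Q_j^*\quad(\text{all }j),\qquad \Lambda_j\#\Gamma_j^*\quad(j\notin I)
\end{equation}
vanish in $\cW(X_I')$.

The map $\Phi_1$ induces an equivalence $\cW(Z,\ff^*)\to\cW(Z,\ff)$ which sends $C_j$ to $K_j$ and linking discs to the corresponding linking discs. So Lemma~\ref{lem:discs} gives, in $\cW(Z,\ff^*)$ and up to shifts,
\begin{equation}\label{eq:relations}
D_{Q_j^*}=0\quad(\text{all }j),\qquad D_{\Lambda_j\#\Gamma_j^*}\simeq C_j\quad(j\notin I).
\end{equation}
Since the order of the handles can be exchanged, we have
$$
Z\cup H_{\ff^*}=X_I'\cup H_{P_1}\cup\dots\cup H_{P_m}.
$$
Consider the composition
$$
\cW(Z,\ff^*)\stackrel{\iota}\longrightarrow\cW(Z\cup H_{\ff^*})\longrightarrow\cW(X_I'),
$$
where the second functor is Viterbo restriction. By Theorem~\ref{thm:GPS}(ii) and (iii), it sends the linking discs of $\ff^*$ to the cocores of $H_{\ff^*}$, and it sends each $C_j$ to zero. Applying it to~\eqref{eq:relations} shows that the cocores of the handles~\eqref{eq:remaining} vanish. The last assertion follows from Theorem~\ref{thm:GPS}(iii).
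\end{proof}

\begin{remark}
Proposition~\ref{prop:boundary} does not use that the fronts of $B$ and $G$ cross, but Theorem~\ref{thm:switching}(b) does. For $h>1$ the link $B\cup G$ would bound a Lagrangian cylinder. The domain $E\cup H_B\cup H_G$ would then contain an exact Lagrangian sphere, and its cocores would not vanish.
\end{remark}

\section{Fillings with prescribed invariants}\label{sec:fillings}

In this section we prove Theorem~\ref{thm:main}. In each case we choose $X_0$ and the spheres $\Lambda_j$ such that, for suitable subsets $I_1,\dots,I_r$, the domain $X_{I_i}$ is obtained from $W_i$ by attaching subcritical handles. We then set $W_i'=X_{I_i}'$.

\subsection*{Wrapped Fukaya categories and symplectic homology}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
After a Weinstein homotopy, $W_i$ is obtained from a subcritical domain $S_i$ by attaching handles along a link of Legendrian spheres. Let $X_0=S_1\bsum\cdots\bsum S_r$, with the connected sums taken away from these links. Let $\Lambda_1,\dots,\Lambda_m$ be all their components, and let $I_i$ be the set of indices which belong to $W_i$. Then $X_{I_i}$ is the boundary connected sum of $W_i$ with the $S_l$, $l\ne i$.

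By Theorem~\ref{thm:switching} the domains $W_i'=X_{I_i}'$ have contactomorphic boundaries, and $\cW(W_i')\to\cW(W_i)$ is an equivalence. The isomorphism of symplectic homology rings follows from Theorem~\ref{thm:HH}.
\end{proof}

\subsection*{Smooth topology}
Let $n\ge3$. We use two results on flexible domains. By Lazarev~\cite{Laz-simp}, every Weinstein domain is homotopic to a flexible domain followed by a smoothly trivial Weinstein cobordism, which has one handle of index $n-1$ and one of index $n$. By Cieliebak--Eliashberg~\cite{CE}, almost symplectomorphic flexible domains are Weinstein homotopic up to diffeomorphism.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
By these results there is a single flexible domain $W_0$ such that each $W_i$ is homotopic to $W_0\cup H_i^{n-1}\cup H_i^n$, where the two handles form a smoothly trivial cobordism. By general position we can assume that the attaching regions for different $i$ are disjoint. Let $X_0$ be $W_0$ with all the handles $H_i^{n-1}$ attached. Let $\Lambda_i\subset\p X_0$ be the attaching sphere of $H_i^n$, and let $I_i=\{i\}$. Then $X_{I_i}$ is obtained from $W_i$ by attaching subcritical handles, so part~(a) holds for $W_i'=X_{I_i}'$ as before.

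The inclusions of $W_0$ into $W_i$ and into $X_{\{1,\dots,r\}}$ are simple homotopy equivalences. By Proposition~\ref{prop:balls} the $V_j$ are balls. So $X_0\bsum V_1\bsum\cdots\bsum V_r$ collapses to $X_0$, and $\Lambda_j\#\Gamma_j^*$ is homotopic to $\Lambda_j$ in it. It follows from~\eqref{eq:XI} that $W_i'$ is simple homotopy equivalent to $X_{\{1,\dots,r\}}$ relative to $X_0$. Hence $W_0\subset W_i'$ is a simple homotopy equivalence, and therefore so is $W_i\subset W_i'$.

For $n\ge3$ the boundary of a Weinstein domain has the same fundamental group as the domain. By van Kampen's theorem, the cobordism $W_i'\setminus W_i$ has the same fundamental group as each of its two boundary components. By excision and duality it is an h-cobordism with vanishing torsion. So it is trivial by the s-cobordism theorem.
\end{proof}

\subsection*{Rabinowitz Floer homology}
Assume that $n\geq3$ and that all $c_1(W_i)$ vanish. For both choices of $X_0$ above we then have $c_1(X_0)=0$, hence $c_1(U)=0$. Since $W_i'$ is obtained from $U$ by attaching cells of dimension $n\ge3$, we get $c_1(W_i')=0$. So Theorem~\ref{thm:main}(c) follows from Theorem~\ref{thm:switching}(b) and the next proposition.

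\begin{proposition}\label{prop:RFH}
Let $X'$ be obtained from a Weinstein domain $X$ by attaching subcritical handles, followed by critical handles whose cocores vanish in $\cW(X')$. Assume that $n\ge3$, $c_1(X')=0$ and $\mathrm{char}\,\bk=0$. Then the transfer map $SH_*(X')\to SH_*(X)$ is an isomorphism, and the rings $RFH_*(\p X',X')$ and $RFH_*(\p X,X)$ are isomorphic.
\end{proposition}

\begin{proof}
For subcritical handles the transfer map is an isomorphism by~\cite{Cieliebak}. For critical handles we use the surgery formulas of Bourgeois--Ekholm--Eliashberg~\cite[\S5]{BEE}, see also~\cite{Ek-surgery}. They state that the homology of the Chekanov--Eliashberg algebra of the attaching link is the wrapped Floer homology of the cocores, and that the transfer map fits into an exact triangle whose third term is the Hochschild homology of this algebra. In our case the algebra is acyclic, so the third term vanishes. This proves the first claim.

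The second claim is deduced as for subcritical handles in~\cite{CO-ES}. Let $C$ be the cobordism $X'\setminus X$, with filling $X$. We use the following properties from~\cite{CO-ES}: excision, the exact triangles of pairs, Poincar\'e duality, and the multiplicativity of the restriction maps
$$
RFH_*(\p X,X)\longleftarrow SH_*(C)\longrightarrow RFH_*(\p X',X').
$$
By the first claim and excision, $SH_*(C,\p^-C)\simeq SH_*(X',X)=0$. Since we work over a field, also $SH^*(C,\p^-C)\simeq SH^*(X',X)=0$. Poincar\'e duality gives $SH_*(C,\p^+C)\simeq SH^{-*}(C,\p^-C)=0$. By the exact triangles of the pairs $(C,\p^\pm C)$, both restriction maps are isomorphisms.
\end{proof}

\begin{remark}
The passage from $W_i$ to $W_i'$ cannot be avoided. If one of the $W_i'$ were the standard ball, then all the others would have vanishing symplectic homology by the theorem of Seidel and Smith~\cite{Seidel}.
\end{remark}

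\section{Cotangent bundles of spheres}\label{sec:spheres}

We use the long exact sequences which relate Rabinowitz Floer homology to symplectic homology and its dual, for a domain and for a Lagrangian, see~\cite{CFO,CO-ES}. In both sequences the map from the dual of symplectic homology to symplectic homology factors through singular homology, so it has finite rank. Consequently, Rabinowitz Floer homology is zero if symplectic homology is zero, and it is infinite dimensional if symplectic homology is infinite dimensional.

We also recall that $SH_*(D^*S^n)$ is the homology of the free loop space of $S^n$, and that the wrapped Floer homology of a fibre is the homology of the based loop space. Both are infinite dimensional over every field.

\subsection*{The closed sector}

\begin{proof}[Proof of Corollary~\ref{cor:vanishing}]
Apply Theorem~\ref{thm:main}(a) to the standard ball $W_1$ and to $W_2=D^*S^n$. For $n\ge3$ we can instead take for $W_1$ the flexible domain which is almost symplectomorphic to $D^*S^n$, see~\cite{CE}. Its symplectic homology vanishes as well~\cite{BEE,MS}. By Theorem~\ref{thm:main}(b), both fillings are then diffeomorphic to $D^*S^n$.
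\end{proof}

For odd $n\ge3$ and $\mathrm{char}\,\bk=0$ we can be explicit, using Theorem~\ref{thm:main}(c) and the description of Rabinowitz loop homology in~\cite{CO-Frob}. We obtain a contact structure on the unit cotangent bundle of $S^n$ with two fillings, both diffeomorphic to $D^*S^n$. For one of them the Rabinowitz Floer homology ring is zero. For the other one it is, after the usual degree shift,
$$
\bk[a,b,b^{-1}]/(a^2),\qquad |a|=-n,\quad |b|=n-1 .
$$

\begin{remark}
For $n\ge4$ there are Weinstein domains diffeomorphic to the ball with nonzero symplectic homology over $\Z/2$, see~\cite{McLean}. Applying Theorem~\ref{thm:main}(b) to such a domain and to the standard ball gives a contact structure on $S^{2n-1}$ with two fillings diffeomorphic to the ball. Symplectic homology with $\Z/2$-coefficients vanishes for exactly one of them.
\end{remark}

\subsection*{The open sector}

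\begin{proof}[Proof of Theorem~\ref{thm:open}]
In the notation of~\S\ref{sec:switching}, let $X_0$ be the ball, $m=1$, and $\Lambda$ the standard unknot. Then $X_0\cup H_\Lambda=D^*S^n$, and the cocore is a fibre. Let
$$
X=U\cup H_{\fg}=(X_0\bsum E)\cup H_B\cup H_G\cup H_{\Lambda\#\Gamma}.
$$
This domain is obtained from $D^*S^n\bsum E$ by attaching handles along $B$ and $G$. Their cocores vanish by Lemma~\ref{lem:vanishing} and Theorem~\ref{thm:GPS}(ii). So Viterbo restriction $\cW(X)\to\cW(D^*S^n)$ is an equivalence, and it takes the cocore $D$ of $H_{\Lambda\#\Gamma}$ to a fibre.

The sphere $A$ avoids $\fg$, so it defines a Legendrian sphere in $\p X$. For both choices $I=\{1\}$ and $I=\varnothing$ we have $X=Z\cup H_\ff$. The disc $K_1$ of~\S\ref{sec:switching} therefore gives two Lagrangian discs $K_\on,K_\off\subset X$ with boundary $A$. Applying $\iota$ to Lemma~\ref{lem:discs}, we find that $K_\on=0$ in $\cW(X)$, whereas $K_\off$ is isomorphic to a shift of $D$. So the wrapped Floer homology of $K_\on$ is zero, and that of $K_\off$ is the homology of $\Omega S^n$. The statement about Rabinowitz Floer homology follows from the long exact sequence.
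\end{proof}

Our construction produces finitely many fillings from finitely many switches, and it leaves the following problem open.

\begin{question}
Which infinite families of categories occur as the wrapped Fukaya categories of Weinstein fillings of a single contact manifold?
\end{question}

\end{document}
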